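\documentclass[a4paper,11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\Adv}{\textsc{Advance}}
\let\geq\geqslant
\let\leq\leqslant

\title{A Near-Linear Time Algorithm for Computing Motorcycle Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the motorcycle graph of $n$ motorcycles in general position can be
computed in $O(n\log^8 n)$ expected time, or in $O(n\log^{11} n)$ time
deterministically. Positions and velocities are arbitrary real numbers. The best
previous bound was $O(n^{4/3+\eps})$, due to Vigneron and Yan.

As a consequence, the straight skeleton of an $n$-vertex polygon in general
position, with any number of holes, can be computed within the same time bounds.
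\end{abstract}

\section{Introduction}

Let the edges of a polygon move inward at unit speed, without changing direction.
The vertices then trace a plane graph, the \emph{straight skeleton} of the
polygon~\cite{AAAG}. It is used to construct roofs, to compute offset polygons and
to reconstruct surfaces.

The hard part of computing a straight skeleton is the interaction between reflex
vertices, which Eppstein and Erickson~\cite{EE} isolated as the \emph{motorcycle
graph} problem. Here $n$ points, the motorcycles, travel along straight lines at
constant speeds and leave tracks behind them. A motorcycle that runs into a track
crashes, and the goal is to find the final tracks. Once the motorcycle graph of its
reflex vertices is known, the straight skeleton of a polygon can be found in
near-linear time~\cite{Bowers,CMV}. The motorcycle graph is therefore the remaining
bottleneck.

The fastest known algorithm, by Vigneron and Yan~\cite{VY}, takes $O(n^{4/3+\eps})$
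time. It keeps a set of non-crossing tentative tracks, extends them by ray shooting,
and shortens them by halving queries. Both operations rest on range searching, and
each of them alone costs about $n^{4/3}$ in total. This is also the best known bound
for detecting an incidence between $n$ points and $n$ lines~\cite{CZ}, so much faster
general-purpose data structures seem out of reach.

In this paper we give a near-linear time algorithm. It also uses non-crossing
tentative tracks and halving, but it needs no range searching. We guess a time $T$,
extend the tracks up to time $T$, and \emph{park} a large non-crossing subset of them
in a data structure. The few remaining motorcycles are simulated recursively, and
they shoot rays among the parked tracks. The data structure remembers the passages
found by earlier rays, which makes ray shooting cheap on average as long as the rays
do not cross each other. True trajectories never cross. So if the rays become
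expensive, or hit many parked tracks, we have a proof that many motorcycles crash
before time $T$. We then make a smaller guess, and the crashes pay for the lost work.
The guesses follow a binary search, which involves only the motorcycles of the current
recursive call.

\subsection{Summary of our results and comparison with previous work}

We work in the real-RAM model, and we make no assumption on the precision of the input.

\paragraph{Motorcycle graphs.}
We compute a motorcycle graph in $O(n\log^8 n)$ expected time by a Las Vegas algorithm
(Theorem~\ref{th:rand}), and in $O(n\log^{11}n)$ worst-case time by a deterministic one
(Theorem~\ref{th:det}). The earlier bounds are $O(n^{17/11+\eps})$ by Eppstein and
Erickson~\cite{EE}, $O(n^{3/2}\log n)$ by Cheng and Vigneron~\cite{CV}, and
$O(n^{4/3+\eps})$ by Vigneron and Yan~\cite{VY}. Near-linear bounds were known only in
special cases, such as a constant number of directions, or $O(\log n)$-bit motorcycles
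that start on the boundary of a simple polygon and move inside it~\cite{VY}. In these
cases the earlier bounds have fewer logarithmic factors than ours.

\paragraph{Straight skeletons.}
We obtain the same two bounds for the straight skeleton of a polygon with holes, in
general position (Corollary~\ref{cor:skeleton}). The previous bound for a polygon with
$r$ reflex vertices was $O(n\log n\log r+r^{4/3+\eps})$~\cite{CMV}. With real
coordinates, the term $r^{4/3+\eps}$ was present even for simple
polygons~\cite{Bowers}. We do not treat degenerate polygons, in which a collision of
reflex vertices may launch a new motorcycle.

\paragraph{Related techniques.}
The closest precedent for our ray shooting structure is the work of Ishaque, Speckmann
and T\'oth~\cite{IST}. They shoot rays that become permanent obstacles, and they charge
the work to the splitting of point sets, as we do. Our rays cannot be made permanent,
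because we do not know which of them are real when we shoot them. We represent faces of
a dual arrangement by pairs of convex hulls, as in~\cite{Implicit,Wang}. Our hierarchy
of parked tracks is in the spirit of the logarithmic method~\cite{BS}.

\subsection{Notation and preliminaries}\label{sec:notation}

We assume $n\geq 2$, and logarithms are in base $2$. As in~\cite{VY}, motorcycle $i$
leaves its starting point $s_i$ at time $0$ and heads for its destination $d_i$ at
constant speed. (A destination at infinity can be replaced by a point on a large
bounding box, found in $O(n\log n)$ time~\cite{VY}.) We write $\tau(i,p)$ for the time
at which it would reach a point $p\in\overline{s_id_i}$. It \emph{crashes} when it
reaches a point that another motorcycle has already visited. Its final position is
$\kappa_i$, with $\kappa_i=d_i$ if it does not crash, and we put
$e_i^*=\tau(i,\kappa_i)$. The \emph{route} of $i$ is the open segment from $s_i$ to
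$d_i$. Its \emph{trajectory} is the open segment from $s_i$ to $\kappa_i$.

We adopt the general position assumptions of~\cite{VY}: the supporting lines are
pairwise non-parallel, no three are concurrent, none contains the starting point or the
destination of another motorcycle, and no two motorcycles reach a point simultaneously.
After a shear, no route is vertical. Beyond this, we only use the following
consequences.
\begin{itemize}
\item[(G1)] Two routes share at most one point. No point lies on three routes, or on
the closures of four routes.
\item[(G2)] If the routes of $i$ and $j$ share a point, denoted by $\chi_{ij}$, then
$\tau(i,\chi_{ij})\neq\tau(j,\chi_{ij})$.
\item[(G3)] The trajectories are pairwise disjoint. If $\kappa_i\neq d_i$, then
$\kappa_i$ lies on the trajectory of a motorcycle $j$ with
$\tau(j,\kappa_i)<\tau(i,\kappa_i)$.
\end{itemize}

\section{Algorithm for Computing Motorcycle Graphs}\label{sec:main}

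This section describes and analyzes the algorithm in terms of two subroutines, which
are implemented in Section~\ref{sec:aux}.

\subsection{Algorithm description}\label{sec:algorithm}

The algorithm maintains a \emph{clock} $t$, which starts at $0$ and never decreases.
For each motorcycle $i$ it maintains an \emph{end time} $e_i$, which starts at
$\tau(i,d_i)$ and never increases. The \emph{track} of $i$ up to time $T$ is the open
segment
\[
\sigma_i(T)=\{p \text{ on the route of } i \;:\; \tau(i,p)<\min(T,e_i)\}.
\]
A \emph{conflict} is a pair $\{i,j\}$ such that $\sigma_i(\infty)$ meets
$\sigma_j(\infty)$. Its \emph{time} is $\max(\tau(i,\chi_{ij}),\tau(j,\chi_{ij}))$.
Thus $\sigma_i(T)$ meets $\sigma_j(T)$ if and only if $\{i,j\}$ is a conflict of time
less than $T$. A conflict is \emph{inside} a set if both its members belong to that
set. To \emph{resolve} a conflict of time $t$ is to set $e_i=t$, where $i$ is the
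member that reaches $\chi_{ij}$ last. Conflicts may disappear, but they never appear.

\paragraph{Ray shooting.}
Our first subroutine shoots rays on a budget. A \emph{query segment} $q$ is a nonempty
subsegment of a route, directed like this route, that does not contain its last
endpoint. It may or may not contain its first endpoint.

\begin{lemma}\label{lem:shoot}
Let $B\geq1$ be an integer. A set of $m\leq n$ pairwise disjoint tracks can be stored
in $O(1+m\log^2n)$ time, so that a track can be deleted in $O(\log^2 n)$ time and the
following holds. Each query $q$ has an integer \emph{cost} $c\in[0,B]$ and takes
$O((c+\log n)\log^2n)$ amortized time. It returns $c$ and a point $r$ of the closure of
$q$, such that the part of $q$ strictly before $r$, called the \emph{cleared part},
meets no stored track. The outcome is one of the following:
\begin{itemize}
\item an \emph{end}: $r$ is the last endpoint of $q$;
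\item a \emph{hit}: $r\in q$ lies on a stored track, which is reported;
\item a \emph{pause}: $r\in q$ and $c=B$.
\end{itemize}
If at most $d$ tracks are deleted, then any subset of the queries whose cleared parts
are pairwise disjoint has total cost at most $\gamma(m\log n+d\log^2n)$, where $\gamma$
is an absolute constant.
\end{lemma}

The last bound holds no matter what the other queries are. A hit or a pause is called a
\emph{stop}.

\paragraph{Halving.}
Our second subroutine is a \emph{halving rule}. It is called with a set $W$ of
motorcycles and a time $U>t$, when every conflict inside $W$ has time greater than $t$
and at least one has time less than $U$. It returns a time $T\in(t,U)$, and it must do
so in $O(|W|\log^3n)$ time. The calls are grouped into sequences. Within a sequence,
$W$ is fixed and $U$ never increases, and after each call either $t$ is raised to $T$
or $U$ is lowered to $T$ before the next call. The rule has \emph{depth} $\lambda$, for
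an integer $\lambda\geq1$, if every such sequence has fewer than $\lambda$ calls.

\paragraph{Levels.}
Let $L$ be the least positive integer with $(4\lambda)^L\geq n$, so $L\leq\log n$. We
set
\[
\theta_k=(4\lambda)^{k-1},\qquad \mu_k=36\lambda L\theta_k,\qquad
B=\left\lceil\gamma\,(432\lambda^2L\log n+3\log^2n)\right\rceil .
\]
There are $L$ levels, numbered $1,\dots,L$. A level is open or closed, and all the
levels above an open level are open. An open level $k$ has a \emph{horizon} $T_k$, a
set $P_k$ of \emph{parked} motorcycles, and an instance $\mathcal D_k$ of
Lemma~\ref{lem:shoot} that stores the tracks $\sigma_j(T_k)$, $j\in P_k$. We put
$T_{L+1}=\max_i\tau(i,d_i)$. Open levels will satisfy $t\leq T_k\leq T_{k+1}$. Let
$A_k$ be the set of motorcycles, crashed or not, that are not parked at any level above
$k$. So $A_L$ contains every motorcycle, and $A_{k-1}=A_k\setminus P_k$ when level $k$
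is open.

\paragraph{Scouts.}
For each open level $k$, every motorcycle $i\in A_{k-1}$ has a \emph{scout} at level
$k$. This is a time $b_{k,i}$ up to which the track of $i$ has been checked against
$\mathcal D_k$. A new scout has value $\tau(i,s_i)$. A scout is \emph{due} if
$b_{k,i}\leq t$, and a due scout is moved as follows. If $b_{k,i}\geq\min(T_k,e_i)$, we
set $b_{k,i}=\infty$. Otherwise we query $\mathcal D_k$ with
\[
q=\{p\in\sigma_i(T_k)\;:\;\tau(i,p)\geq b_{k,i}\}.
\]
After an end we set $b_{k,i}=\infty$, and after a stop we set $b_{k,i}=\tau(i,r)$. If
the query hits the track of $j$, we also \emph{evict} $j$: we remove it from $P_k$ and
$\mathcal D_k$, and we give it a new scout at each open level $k'\leq k$. To
\emph{settle} the scouts is to move due scouts, in any order, until none is due.

A stopped scout therefore waits until the clock catches up with it. This is what limits
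the work spent beyond a crashing point.

\paragraph{Advancing the clock.}
The procedure $\Adv(k)$ is called when the open levels are $k+1,\dots,L$. It brings the
clock to $T_{k+1}$, unless it is interrupted. The whole algorithm is one call to
$\Adv(L)$, after which we output the end times.

The procedure $\Adv(0)$ repeats the following while $t<T_1$. It settles the scouts. It
then moves the clock to the minimum of $T_1$, the values of all the scouts, and the
times of the conflicts inside $A_0$, which are found by brute force. Finally, if there
is a conflict of time $t$ inside $A_0$, it resolves one.

For $k\geq1$, the procedure $\Adv(k)$ repeats the following while $t<T_{k+1}$: it
settles the scouts, and then runs a \emph{phase}. At the start of a phase, we let $W$
be the current set $A_k$. For $i\in W$, let $\beta_i=\min_{k'>k}b_{k',i}$, with
$\beta_i=\infty$ if $k=L$. Let $U_0$ be the minimum of $T_{k+1}$ and the $\mu_k$th
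smallest $\beta_i$, with $U_0=T_{k+1}$ if $|W|<\mu_k$. As no scout is due, $U_0>t$. We
set
\[
G=\{i\in W\;:\;\beta_i\geq U_0\},\qquad U=U_0 .
\]
The sets $W$ and $G$ stay fixed during the phase. While $t<U$, the phase runs a
\emph{round}:
\begin{itemize}
\item[(1)] Resolve all the conflicts of time $t$ inside $W$.
\item[(2)] If the tracks $\sigma_i(U)$, $i\in W$, are pairwise disjoint, set $T_k=U$
and call the round \emph{final}. Otherwise, obtain $T_k$ from the halving rule applied
to $W$ and $U$.
\item[(3)] Find a maximal set of pairwise disjoint conflicts of time less than $T_k$
inside $G$. If it has at least $\theta_k$ conflicts, the round \emph{fails} and
Step~(4) is skipped.
\item[(4)] Open level $k$: let $P_k$ consist of the members of $G$ that are in none of
the chosen conflicts, build $\mathcal D_k$, and give each member of $A_{k-1}$ a new
scout at level $k$. Call $\Adv(k-1)$. Then close level $k$, discarding $P_k$,
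$\mathcal D_k$ and the scouts at this level.
\end{itemize}
After a failed round, we set $U=T_k$.

\paragraph{Interruptions.}
After each query, and the eviction that it may cause, we test two conditions at every
open level $k$.
\begin{itemize}
\item The current round \emph{fails} if the queries to $\mathcal D_k$ have produced
$3\theta_k$ hits, or if their total cost exceeds $2\theta_kB$.
\item The current phase \emph{overflows} if $|A_k\setminus W|$ has reached $\mu_k$,
that is, if $\mu_k$ motorcycles have been evicted from higher levels since it began.
\end{itemize}
One query cannot trigger both conditions at the same level. If a condition is
triggered, let $k$ be the highest level where this happens. We abandon the call to
$\Adv(k-1)$ with all its recursive calls, and we close level $k$ and the levels below
it. After a failure, the phase continues with $U=T_k$. After an overflow, the phase is
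over and $\Adv(k)$ proceeds to its next iteration. The clock, the end times and the
higher levels are never rolled back.

\subsection{Proof of correctness}

We say that the state is \emph{valid} if $e_i\geq e_i^*$ for all $i$, and no conflict
has time less than $t$. Motorcycle $i$ is \emph{pending} if $e_i^*<e_i$, which means
that it crashes and its crash has not been recorded yet.

\begin{lemma}\label{lem:valid}
The following holds in a valid state.
\begin{itemize}
\item[(a)] If $i$ is pending, then $e_i^*\geq t$.
\item[(b)] Every conflict $\{i,j\}$ has a pending member, say $i$, with
$e_i^*\leq\tau(i,\chi_{ij})$.
\item[(c)] Resolving a conflict of time $t$ sets $e_i=e_i^*$ for a pending motorcycle
$i$, and keeps the state valid.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By (G3), $\kappa_i$ lies on the trajectory of a motorcycle $j$ that gets there
before $i$. As $e_j\geq e_j^*$ and $e_i>e_i^*$, the pair $\{i,j\}$ is a conflict of
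time $e_i^*$. Hence $e_i^*\geq t$.

(b) By (G3), one of the two trajectories, say that of $i$, does not contain
$\chi_{ij}$. Then $e_i^*\leq\tau(i,\chi_{ij})<e_i$.

(c) Let $\tau(j,\chi_{ij})<\tau(i,\chi_{ij})=t$. By (a), the member given by (b) cannot
be $j$. So it is $i$, and $t\leq e_i^*\leq t$.
\end{proof}

We only resolve conflicts between motorcycles that are not parked, so a stored track
does not change while it is stored. Each open level $k$ thus satisfies two invariants.
\begin{itemize}
\item[(I1)] The tracks $\sigma_j(T_k)$, $j\in P_k$, are pairwise disjoint.
\item[(I2)] For $i\in A_{k-1}$ and $j\in P_k$, the track $\sigma_i(\min(b_{k,i},T_k))$
is disjoint from $\sigma_j(T_k)$.
\end{itemize}
The first follows from maximality in Step~(3). The second holds because
$\sigma_i(\min(b_{k,i},T_k))$ is covered by the cleared parts of the queries of the
scout, and $P_k$ only shrinks. Note also that the value of a scout never decreases, and
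that the cleared parts of its queries are pairwise disjoint.

\begin{lemma}\label{lem:correct}
The state is always valid. When the algorithm terminates, $e_i=e_i^*$ for all $i$.
\end{lemma}
\begin{proof}
The initial state is valid. By Lemma~\ref{lem:valid}(c), we only need to consider a
step of $\Adv(0)$ that moves the clock to a time $t'$. Suppose that a conflict
$\{i,j\}$ has time less than $t'$. By the choice of $t'$, it is not inside $A_0$. Let
$k$ be the highest level at which one of its members, say $j$, is parked. As
$t'\leq T_1\leq T_k$, the track $\sigma_i(t')$ meets $\sigma_j(T_k)$. By (I1) we have
$i\notin P_k$, so $i\in A_{k-1}$. But $t'\leq b_{k,i}$, which contradicts (I2).

At termination $t=T_{L+1}$. A pending motorcycle would satisfy $e_i^*<e_i\leq t$,
contrary to Lemma~\ref{lem:valid}(a).
\end{proof}

\subsection{Analysis}

The rest of this section proves the following bound.

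\begin{theorem}\label{th:analysis}
Given a halving rule of depth $\lambda$, the motorcycle graph of $n$ motorcycles can be
computed in $O(n\lambda^3\log^5n)$ time.
\end{theorem}

We first bound the size of a round. We then show that a failed round certifies many
crashes, and that a phase has few rounds. Finally we count the rounds.

\begin{lemma}\label{lem:size}
We have $|A_k|\leq3\mu_{k+1}$ throughout any call to $\Adv(k)$. In a round at level
$k$, the queries to $\mathcal D_k$ have total cost at most $3\theta_kB$, and they
produce at most $3\theta_k$ hits and at most $6\theta_k$ stops. Any subset of these
queries with pairwise disjoint cleared parts has total cost at most $\theta_kB$.
\end{lemma}
\begin{proof}
The round is interrupted as soon as it has $3\theta_k$ hits or its cost exceeds
$2\theta_kB$. So its cost is at most $2\theta_kB+B\leq3\theta_kB$, and it has at most
$3\theta_k$ pauses.

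We have $|A_L|=n\leq\theta_{L+1}\leq3\mu_{L+1}$. When level $k$ is open, $A_{k-1}$
consists of at most $\mu_k$ members of $A_k\setminus W$, fewer than $\mu_k$ members of
$W\setminus G$, fewer than $2\theta_k$ motorcycles chosen in Step~(3), and at most
$3\theta_k$ motorcycles evicted from level $k$. Hence
$|A_{k-1}|\leq2\mu_k+5\theta_k\leq3\mu_k$.

The last claim is Lemma~\ref{lem:shoot} with $m\leq3\mu_{k+1}=432\lambda^2L\theta_k$
and $d\leq3\theta_k$.
\end{proof}

\begin{lemma}\label{lem:fail}
If a round at level $k$ starts with the clock at $t_0$ and fails, then at least
$\theta_k$ motorcycles crash at a time in $[t_0,T_k)$.
\end{lemma}
\begin{proof}
Let $F$ be the set of motorcycles that crash at a time in $[t_0,T_k)$. By
Lemma~\ref{lem:valid}(a), if $i$ is pending at some moment of the round and
$e_i^*<T_k$, then $i\in F$. In particular, for a conflict of time less than $T_k$, the
member given by Lemma~\ref{lem:valid}(b) is in $F$. This proves the claim when the
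round fails in Step~(3).

Say that a query of the scout $b_{k,i}$ \emph{overshoots} if its answer $r$ satisfies
$\tau(i,r)>e_i^*$. As $\tau(i,r)\leq\min(T_k,e_i)$, we then have $i\in F$. Moreover,
this is the last query of the scout. Indeed, a later query would require
$e_i^*<b_{k,i}\leq t$ and $b_{k,i}<e_i$, so $i$ would be pending with $e_i^*<t$.

Suppose that the round fails with $3\theta_k$ hits. When the scout of $i$ hits the
track of $j$, the pair $\{i,j\}$ is a conflict of time less than $T_k$. We charge the
hit to the member given by Lemma~\ref{lem:valid}(b), which is in $F$. A motorcycle is
charged at most once for being hit, since it is then evicted. A motorcycle $i$ is
charged for a hit $r$ of its own scout only if $\tau(i,r)\geq e_i^*$. At most one such
hit overshoots. At most one has $r=\kappa_i$, because by (G1) only one other route
contains this point, and its motorcycle is evicted. So each member of $F$ is charged at
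most three times, and $|F|\geq\theta_k$.

Suppose finally that the total cost exceeds $2\theta_kB$. If a query does not
overshoot, then its cleared part lies in the trajectory of its motorcycle. By (G3),
these cleared parts are pairwise disjoint, so these queries cost at most $\theta_kB$ by
Lemma~\ref{lem:size}. Hence the overshooting queries cost more than $\theta_kB$. Each
costs at most $B$, and they belong to distinct members of $F$. So $|F|>\theta_k$.
\end{proof}

The halving rule only looks at $W$, although other motorcycles join $A_k$ during a
phase. The next proof shows that they do no harm. This is the reason for parking only
members of $G$.

\begin{lemma}\label{lem:final}
A final round does not fail. A phase has at most $\lambda$ rounds.
\end{lemma}
\begin{proof}
Consider a phase at level $k$, and let $\overline W$ be the set of motorcycles not in
$W$. We claim that
\begin{equation}\label{eq:outside}
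\sigma_i(U_0)\cap\sigma_j(U_0)=\emptyset
\quad\text{for all distinct } i\in G\cup\overline W \text{ and } j\in\overline W .
\end{equation}
As tracks only shrink, it suffices to check this at the start of the phase, when every
member of $\overline W$ is parked above level $k$. Let $j\in P_{k'}$. By symmetry we
may assume that $i$ is not parked above level $k'$. If $i\in P_{k'}$, we apply (I1).
Otherwise $i\in A_{k'-1}$, and by (I2) it is enough to show that $b_{k',i}\geq U_0$.
For $i\in G$, this follows from the definition of $G$. If $i\in P_{k''}$ with
$k<k''<k'$, then $i$ belongs to the set $G$ of the current phase at level $k''$, so
$b_{k',i}\geq T_{k''}\geq U_0$. This proves~\eqref{eq:outside}.

In a final round we have $T_k=U\leq U_0$, and the tracks $\sigma_i(T_k)$, $i\in W$, are
pairwise disjoint. Together with~\eqref{eq:outside}, this shows that no member of $G$
is in a conflict of time less than $T_k$. So Step~(3) finds no conflict, and no query
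to $\mathcal D_k$ is a hit. The queries to $\mathcal D_k$ by members of $W$ have
pairwise disjoint cleared parts. By~\eqref{eq:outside}, so do the queries by members of
$\overline W$. By Lemma~\ref{lem:size}, the total cost is at most $2\theta_kB$, so the
round does not fail.

A final round therefore ends its phase: it brings the clock to $U$, or the phase
overflows or is abandoned. Every other round calls the halving rule, and if the phase
continues after it, then $t=T_k$ or $U=T_k$. So there are fewer than $\lambda$ such
rounds.
\end{proof}

Consider any finite initial part of the execution. Let $R_k$ be the number of rounds
started at level $k$, and let $Z=\sum_{k=1}^L\theta_kR_k$. By Lemma~\ref{lem:size},
there are at most $3Z$ evictions and at most $6Z$ stops in total.

\begin{lemma}\label{lem:count}
We have $Z\leq2(L+1)\lambda n$.
\end{lemma}
\begin{proof}
Put $R_{L+1}=1$, and fix a level $k$. There are at most $R_{k+1}$ calls to $\Adv(k)$,
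so at most $R_{k+1}$ phases at level $k$ are the last one started in their call.
Consider any other phase, and suppose that it takes the clock from $t_1$ to $t_2$. Then
$t_2<T_{k+1}$, and one of three cases occurs.
\begin{itemize}
\item The phase overflows. Then $\mu_k$ evictions occur during it. There are at most
$3Z/\mu_k$ such phases.
\item The clock reaches $U$, and some round of the phase has failed. Then $t_2$ is the
horizon of the last failed round. By Lemma~\ref{lem:fail}, at least $\theta_k$
motorcycles crash at a time in $[t_1,t_2)$. These intervals are disjoint for distinct
phases at level $k$, so there are at most $n/\theta_k$ such phases.
\item The clock reaches $U$, and no round has failed. Then $t_2=U_0<T_{k+1}$, so at the
start of the phase at least $\mu_k$ scouts have values in $(t_1,t_2]$. Each of these
values was set by a different stop. The intervals are again disjoint, so there are at
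most $6Z/\mu_k$ such phases.
\end{itemize}
By Lemma~\ref{lem:final}, it follows that
\[
\theta_kR_k\leq\lambda\theta_k\left(R_{k+1}+\frac{9Z}{\mu_k}+\frac n{\theta_k}\right)
=\lambda\theta_kR_{k+1}+\frac Z{4L}+\lambda n .
\]
The first term on the right equals $\theta_{k+1}R_{k+1}/4$ if $k<L$. It is at most
$\lambda n$ if $k=L$, since $\theta_L\leq n$. Summing over $k$ gives
$Z\leq Z/4+\lambda n+Z/4+L\lambda n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:analysis}]
We keep the scouts of each open level in a priority queue. Consider a round at level
$k$. By Lemma~\ref{lem:size}, $|A_k|=O(\theta_k\lambda^2\log n)$.

In Step~(1), the tracks $\sigma_j(t)$, $j\in W$, are pairwise disjoint because the
state is valid. So one plane sweep finds the motorcycles whose position at time $t$
lies on one of them. The test in Step~(2) is the sweep of Shamos and Hoey~\cite{SH}.
Step~(3) is the same sweep, except that when two neighboring tracks are found to
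intersect, we record the pair, remove both tracks, and continue. These sweeps take
$O(|W|\log n)$ time. Including the halving rule, the construction of $\mathcal D_k$,
the deletions, and the initialization of the phase if this is its first round, we spend
$O(\theta_k\lambda^2\log^4n)$ time.

The round has at most $3\mu_k$ scouts at level $k$, and at most $6\theta_k$ stops. So
it makes $O(\mu_k)$ queries to $\mathcal D_k$, of total cost at most $3\theta_kB$.
Together with the queue operations and the tests for interruptions, they take time
\[
O\bigl((\theta_kB+\mu_k\log n)\log^2n\bigr)=O(\theta_k\lambda^2\log^4n).
\]
All the rounds together thus take $O(Z\lambda^2\log^4n)$ time.

It remains to consider $\Adv(0)$. An iteration that is not the last of its call
resolves a conflict, or raises the clock to a value set by a stop. The former happens
at most $n$ times by Lemma~\ref{lem:valid}(c), and the latter at most once per stop. So
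there are at most $R_1+n+6Z$ iterations. Apart from moving scouts, each takes
$O(\mu_1^2)=O(\lambda^2\log^2n)$ time.

By Lemma~\ref{lem:count}, every finite initial part of the execution takes
$O(n\lambda^3\log^5n)$ time. Hence the algorithm terminates within this bound, and its
output is correct by Lemma~\ref{lem:correct}.
\end{proof}

\section{Auxiliary Data Structures}\label{sec:aux}

We now prove Lemma~\ref{lem:shoot} and give two halving rules. We use the standard
\emph{segment tree} of a set of $m$ tracks~\cite{book}. It is a balanced binary tree
whose leaves are, from left to right, the vertical lines through the endpoints of the
tracks and the open strips into which these lines cut the plane. The \emph{slab} of a
node is the union of the leaves in its subtree. Each track is partitioned into
$O(\log n)$ \emph{pieces}. Each piece is stored at a node, and has the same projection
on the $x$-axis as the slab of this node. A track has a piece in the subtree of $v$ for
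only $O(\log n)$ nodes $v$. For such a node, the union of these pieces is the
intersection of the track with the slab of $v$.

\subsection{Ray shooting}\label{sec:shoot}

We build the segment tree of the given tracks. The pieces at a node are disjoint, and
we keep them in a balanced search tree in vertical order. A deletion removes the pieces
of the track from these search trees. This gives the preprocessing and deletion times
of Lemma~\ref{lem:shoot}.

Let $X_v$ be the set of endpoints of all the pieces initially stored in the subtree of
$v$. It lies in the closure of the slab of $v$, and deletions do not change it. A
non-vertical line that avoids $X_v$ splits it into an upper and a lower part, and we
call this partition the \emph{cut} of the line at $v$. The cut determines which pieces
of the subtree the line meets. It is \emph{free} if all these pieces have been deleted.
A free cut remains free forever.

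Each node has a \emph{table} of free cuts, which is initially empty. A cut is
represented by the lower hull of its upper part and the upper hull of its lower part.
Hulls are stored in balanced search trees that are updated by path copying~\cite{ST},
so they can be split and concatenated in $O(\log n)$ time without being destroyed.

\paragraph{Searching a table.}
Given the supporting line $\ell$ of a route, we need to find its cut in the table of
$v$, if it is there. Identify the line $y=ax+b$ with the point $(a,b)$, and fix a
number $M$ larger than the absolute slope of every route. The lines with $|a|<M$ that
have a given cut form the open convex region
\[
\{(a,b)\;:\;|a|<M,\ f(a)<b<g(a)\}.
\]
Here $f(a)$ is the maximum of $y-ax$ over the lower part, and $g(a)$ is its minimum over
the upper part. Both can be evaluated in $O(\log n)$ time from the hulls. Distinct cuts
have disjoint regions.

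When we insert the cut of a line $\ell$, we compute a leftmost and a rightmost point of
the closure of its region. The function $g-f$ is concave, and it is positive at the
slope of $\ell$. So this takes $O(\log^2n)$ time, by binary search over the breakpoints
of $f$ and of $g$. We join both points to the point $\ell$ by line segments. The
resulting path, without its two ends, is the \emph{spine} of the cut. It lies in the
region and has the same projection on the $a$-axis. In particular, the spines are
pairwise disjoint.

If a point lies in the region of a stored cut, then by convexity the spine of this cut
passes through the point, or is the first spine above it or below it. So a search
reduces to vertical ray shooting among the spines, followed by $O(1)$ evaluations of
$f$ and $g$. A table holds at most $n$ cuts, one per supporting line. Static vertical
ray shooting among $s$ non-crossing segments takes $O(s\log s)$ preprocessing time and
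$O(\log s)$ query time~\cite{ST}. With the logarithmic method~\cite{BS}, a search or an
insertion thus takes $O(\log^2n)$ amortized time.

\paragraph{Answering a query.}
Let $\ell$ be the supporting line of $q$. By symmetry, assume that $q$ is directed to
the right. We say that $q$ \emph{spans} $v$ if its projection on the $x$-axis contains
that of the slab of $v$. We visit the root, where a visit to a node $v$ is as follows.
\begin{itemize}
\item[(i)] If $q$ does not meet the slab of $v$, return.
\item[(ii)] If $q$ spans $v$ and the table of $v$ contains the cut of $\ell$, return
this cut.
\item[(iii)] Find by binary search the first point of $q$ on a piece stored at $v$. If
there is one, \emph{truncate} $q$ by removing this point and everything after it.
\item[(iv)] If $v$ is not a leaf, visit its left child and then its right child.
\item[(v)] If $q$ still spans $v$, we say that $v$ is \emph{completed}. In this case,
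if $\ell$ contains a point of $X_v$, report this fact to the parent. Otherwise, compute
the cut of $\ell$ at $v$, insert it in the table, and return it.
\end{itemize}
At the end we return the last endpoint $r$ of the current segment $q$. The outcome is a
hit if $q$ was truncated, and an end otherwise.

The \emph{cost} of the query is the number of internal nodes that it completes. If the
cost reaches $B$ at a node $v$, we halt after Step~(v), and we return the point $r$ of
$\ell$ on the right boundary of the slab of $v$. If $r$ is the last endpoint of the
current segment $q$, the outcome is as above. Otherwise it is a pause.

By induction, when $v$ is completed, $\ell$ meets no remaining piece in the subtree of
$v$. So the tables only receive free cuts, and Step~(ii) skips no intersection. Every
point of $q$ before $r$ has therefore been checked against all the pieces that could
contain it, and the answer is correct.

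\paragraph{Query time.}
If $v$ is completed, then each of its children has returned a cut or reported a point
on $\ell$. The other points of $X_v$ are endpoints of pieces at $v$, so they lie on the
two lines that bound the slab. We keep them in two static sorted arrays. A binary search
in each array tests whether one of them is on $\ell$, and finds the nearest ones above
and below $\ell$, which are the only ones that matter for the hulls. Each new hull is
then obtained by merging $O(1)$ hulls that are separated by vertical lines. A merge
needs one common tangent~\cite{OvL} and $O(1)$ splits and concatenations. So a visit
takes $O(\log^2n)$ amortized time, not counting the recursive calls.

Consider an internal node that reaches Step~(iv) and is not completed. Either it is an
ancestor of the node where we halt, or at Step~(v) the closure of its slab contains an
endpoint of the current segment $q$. If this is the last endpoint, then $q$ meets no
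slab further to the right, so this endpoint is $r$. Hence there are $O(\log n)$ such
nodes. A query of cost $c$ thus visits $O(c+\log n)$ nodes, as required.

\paragraph{Total cost of disjoint queries.}
Fix a set of queries with pairwise disjoint cleared parts, and an internal node $v$. We
define two kinds of \emph{objects} at $v$. A track that is never deleted and has a
piece in the subtree of $v$ gives one object, its intersection with the slab of $v$.
Each point of $X_v$ that comes from a track deleted at some time is also an object. If
$a_v$ is the number of objects at $v$, then $\sum_va_v=O(m\log n+d\log^2n)$.

Consider the queries of our set that complete $v$. The slab of $v$ has nonempty
interior, and their cleared parts cross this interior from side to side. So they come
from distinct routes, and their lines are totally ordered from bottom to top within the
slab. None of these lines meets an object of the first kind.

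First take the lines that avoid $X_v$. Their cuts are pairwise distinct, since a query
whose cut is already in the table returns at Step~(ii). Their lower parts are nested,
and no object is split by any of these cuts. So there are at most $a_v+1$ such lines.

Any other line contains an object of the second kind, or one of the two endpoints of an
object of the first kind. This point lies on the closure of the corresponding route. By
(G1), there are at most $6a_v$ such queries.

So our queries complete $v$ at most $7a_v+1$ times. Summing over the $O(m)$ internal
nodes gives a total cost of $O(m\log n+d\log^2n)$. This completes the proof of
Lemma~\ref{lem:shoot}.

\subsection{Randomized halving}

As in randomized slope selection~\cite{Mat}, we approximate a median crossing by
sampling. Let $w=|W|$, and let $N\geq1$ be the number of conflicts of time less than
$U$ inside $W$. These conflicts are the crossings among the tracks $\sigma_i(U)$,
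$i\in W$, and all their times lie in $(t,U)$.

We run the sweep of Bentley and Ottmann~\cite{BO} on these tracks, and we abort it if it
finds more than $w$ crossings. This takes $O(w\log n)$ time. If it is not aborted, we
return the median time of the $N$ conflicts. Otherwise $N>w$, so a random pair from $W$
is one of these conflicts with probability at least $2/w$. We draw
$\lceil Cw\log n\rceil$ independent random pairs, where $C$ is a large constant, and we
return the median time of those that are among the $N$ conflicts. By Chernoff bounds,
with probability at least $1-n^{-3}$ we obtain a time $T$ such that at most $3N/4$ of
the conflicts are strictly earlier than $T$, and at most $3N/4$ are strictly later.

In this event, the conflicts counted at the next call of the sequence are among those
counted now, and they lie strictly on one side of $T$. So $N$ drops by a factor of at
least $4/3$. As $N<n^2/2$ initially, a sequence in which all the calls succeed has fewer
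than $\lambda=\lceil5\log n\rceil+1$ calls.

We run the algorithm with this value of $\lambda$. We restart it from scratch if a
sample contains no conflict, or if a phase is about to make its $\lambda$th call. The
analysis of Section~\ref{sec:main} applies to each attempt up to that point. So an
attempt takes $O(n\log^8n)$ time and makes $O(n\log^2n)$ calls, and it is restarted with
probability $O(n^{-2}\log^2n)$. We have proved the following.

\begin{theorem}\label{th:rand}
The motorcycle graph of $n$ motorcycles in general position can be computed by a Las
Vegas algorithm in $O(n\log^8n)$ expected time.
\end{theorem}

\subsection{Deterministic halving}

To avoid sampling, we get rid of the conflicts in $O(\log n)$ stages, each of which only
involves crossings between two families of disjoint tracks. Such crossings have a
compact description, given by the hereditary segment tree of Chazelle et
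al.~\cite{CEGS}. We need it in the following form.

\begin{lemma}\label{lem:grids}
Suppose that $m\leq n$ tracks are colored red and blue, and that tracks of the same
color are disjoint. In $O(m\log^3n)$ time we can construct $O(m\log^2n)$ implicit sorted
lists, with constant-time access to any entry, whose entries are the two times
$\tau(i,\chi_{ij})$ and $\tau(j,\chi_{ij})$ of each crossing, once each.
\end{lemma}
\begin{proof}
Build the segment tree of all the tracks. A crossing lies on one red piece and one blue
piece, and their nodes are on a common path from the root. We deal with the crossings
whose red piece is in the subtree of the node $v$ of the blue piece. The remaining ones
are handled in the same way, with the colors exchanged and with proper descendants of
$v$ only.

Sort the blue pieces at $v$ vertically, and build a balanced tree on this order. A red
track with a piece in the subtree of $v$ crosses an interval of these blue pieces. We
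find this interval by binary search, split it into $O(\log n)$ canonical intervals of
the balanced tree, and assign the red track to each of them. A canonical interval and
the red tracks assigned to it form a \emph{grid}, in which every red track crosses every
blue piece. Each crossing belongs to exactly one grid, and the grids have $O(m\log^2n)$
members in total.

Each red track of a grid meets the blue pieces in their vertical order, or in the
reverse order. Between two blue pieces, the red tracks are disjoint segments that join
the bottom and the top of a trapezoid. So they appear in the same left-to-right order
along every blue piece, and one sort finds this order. Each member of a grid now gives
one list: the times at which its motorcycle reaches its crossings in the grid.
\end{proof}

Fix an order on $W$. For $h=0,\dots,\lceil\log n\rceil$, cut $W$ into consecutive
\emph{$h$-blocks} of $2^h$ motorcycles, the last of which may be smaller. When the rule
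is called, we find the least $h$ such that some $h$-block contains a conflict of time
less than $U$. This takes $O(|W|\log^2n)$ time by plane sweeps~\cite{SH}.

We have $h\geq1$, and the tracks $\sigma_i(U)$ within each $(h-1)$-block are pairwise
disjoint. So we can apply Lemma~\ref{lem:grids} to every $h$-block, with one color for
each of its $(h-1)$-blocks. We restrict all the lists to the interval $(t,U)$ by binary
search. Let $N$ be the number of remaining entries. Then $1\leq N<n^2$, because the time
of some conflict is among them. We return the weighted median $T$ of the medians of the
nonempty lists, each weighted by the length of its list. At least $N/4$ entries are at
most $T$, and at least $N/4$ entries are at least $T$. With linear-time selection, the
call takes $O(|W|\log^3n)$ time.

Within a sequence of calls, $h$ never decreases, since $U$ does not increase and no
conflict appears. If two consecutive calls have the same $h$, then the entries of the
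second are entries of the first that lie strictly on one side of $T$, so there are at
most $3N/4$ of them. Hence each value of $h$ accounts for $O(\log n)$ calls, and the
rule has depth $O(\log^2n)$. Theorem~\ref{th:analysis} now gives our deterministic
bound.

\begin{theorem}\label{th:det}
The motorcycle graph of $n$ motorcycles in general position can be computed
deterministically in $O(n\log^{11}n)$ time.
\end{theorem}

\section{Application to Straight Skeleton Computation}

Let $P$ be a polygon with $n$ vertices, possibly with holes. Its \emph{induced
motorcycle graph} has one motorcycle per reflex vertex. This motorcycle has the initial
position and velocity of the vertex in the shrinking process, and it also crashes when
it reaches the boundary of $P$. (As usual, we allow square roots in order to compute
these velocities.) We use the following reduction.

\begin{theorem}[Cheng, Mencel and Vigneron~\cite{CMV}]\label{th:reduction}
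If a polygon, possibly with holes, has $n$ vertices of which $r$ are reflex, then its
straight skeleton can be obtained deterministically from its induced motorcycle graph
in $O(n\log n\log r)$ time.
\end{theorem}

We say that $P$ is in \emph{general position} if the following holds. The supporting
line of each motorcycle contains no vertex of $P$ other than its starting point. No
three of the lines supporting the motorcycles and the edges meet at a point that is not
a vertex of $P$. No two motorcycles would reach a point simultaneously.

To account for the boundary, we replace each edge of $P$ by a motorcycle that travels
along it during the time interval $[-1,0]$. The motorcycles of the reflex vertices start
at time $0$, and their destinations are placed outside a bounding box of $P$. The
resulting instance has at most $2n$ motorcycles and satisfies (G1)--(G3). Its
trajectories are the edges of $P$ and those of the induced motorcycle graph.

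Sections~\ref{sec:main} and~\ref{sec:aux} use the starting times only through two facts:
$\tau(i,s_i)\leq0$ for all $i$, and the initial state with $t=0$ is valid. The second
fact still holds, because the open edges of $P$ are pairwise disjoint. So
Theorems~\ref{th:rand} and~\ref{th:det} apply to this instance, and
Theorem~\ref{th:reduction} yields our last result.

\begin{corollary}\label{cor:skeleton}
The straight skeleton of a polygon in general position, with $n$ vertices and any number
of holes, can be computed in $O(n\log^8n)$ expected time, or deterministically in
$O(n\log^{11}n)$ time.
\end{corollary}

\end{document}
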